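\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=30mm,right=30mm,bottom=27mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathbb X}
\newcommand{\U}{\mathbb U}
\newcommand{\V}{\mathbb V}
\newcommand{\M}{\mathcal M}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Bb}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\JJ}{\mathcal J}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\dt}{\partial_t}
\newcommand{\lin}{\mathrm{lin}}
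\newcommand{\dv}{\operatorname{div}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\hn}[1]{[\![#1]\!]}

\begin{document}
\title[Anderson stochastic quantization in three dimensions]{The Anderson stochastic quantization equation\\ on $\T^3$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the cubic stochastic quantization equation with a spatial white noise potential in dimension three, on tori and on the whole space. One deterministic constant renormalizes both the potential and the nonlinearity. Solutions are global for all initial data, with no condition at infinity, and they come down from infinity. For almost every potential, the dynamics on a torus is reversible for its Gibbs measure and converges to it exponentially fast. On $\R^3$, where the Anderson Hamiltonian is not bounded below, the periodic Gibbs measures are tight and their limit points are reversible.
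\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The $\Phi^4_3$ equation in a white noise environment}
Let $\M$ be either $\R^3$ or a torus $\T_\ell=(\R/\ell\Z)^3$, with $\ell\ge20$ for convenience. Given $\lambda>0$ and $m\in\R$, this paper deals with the equation
\begin{equation}\label{SQE}
\dt u+\mathcal Hu+\lambda u^3+mu=\sqrt2\,\zeta,\qquad \mathcal H\approx-\Delta+\xi .
\end{equation}
Here $\xi$ and $\zeta$ are independent white noises on $\M$ and on $\R\times\M$. For fixed $\xi$, this is the Langevin dynamics of the formal Gibbs measure
\begin{equation}\label{Gibbs}
d\rho(u)\propto\exp\Big(-\int_\M\Big[\frac12u\mathcal Hu+\frac\lambda4u^4+\frac m2u^2\Big]dx\Big)du .
\end{equation}

Eulry, Mouzard and Robert \cite{EMR} studied this model on closed surfaces, for any defocusing polynomial. They constructed the Gibbs measure, and proved that solutions started from it are global and leave it invariant. Eulry and Mouzard \cite{EM} then obtained global well-posedness for all data and exponential mixing for the cubic equation on $\T^2$. See also \cite{BDZ} for the wave equation. These works are two-dimensional and in finite volume. The nonlinearity in \cite{EMR,EM} is Wick ordered with respect to the free field of $\mathcal H$, so the counterterm is a random function of $x$. The joint effect of the two noises is left aside in \cite[Remark 1.4]{EMR}.

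In dimension three each noise is well understood separately. For $\xi=0$, we refer to \cite{Hai,CC} for local solutions, to \cite{MW,GH,MoW} for global bounds, to \cite{HMa} for invariance, and to \cite{DHYZ} for well-posedness on $\R^3$. For the operator $\mathcal H$ and its heat flow, see \cite{HL2,Lab,GUZ,MO}. On $\R^3$ its spectrum is the whole real line \cite{HsL}.

Three difficulties appear when the noises are combined. First, Wick ordering is no longer enough, and the remaining renormalization must be carried out for an operator whose eigenfunctions have regularity below $\frac12$. Second, the Wick counterterm fluctuates with $\xi$ as a distribution of regularity below $-\frac12$, which cannot be multiplied by the solution. Third, on $\R^3$ the operator $\mathcal H$ has no free field.

\subsection{Main results and outline of the proof}
Fix a smooth even probability density $\varrho$ supported in the unit ball. For $\eps\in(0,1]$, let $\xi_\eps$ and $\zeta_\eps$ be the spatial convolutions of the noises with $\varrho_\eps=\eps^{-3}\varrho(\cdot/\eps)$. We approximate \eqref{SQE} by
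\begin{equation}\label{Reg}
\dt u_\eps-\Delta u_\eps+\xi_\eps u_\eps+\lambda u_\eps^3+(m-c_\eps)u_\eps=\sqrt2\,\zeta_\eps .
\end{equation}
A solution is a continuous function satisfying \eqref{Reg} in the sense of distributions.

Let $G$ be radial, supported in the unit ball, smooth away from $0$ and equal to $(4\pi|x|)^{-1}$ near $0$. Set $W_\eps=-G*\xi_\eps$. Fix $\eta\in(\frac12,\frac23)$, and let $E=\Cc^{-\eta}_{\rm loc}(\M)$ be the closure of the smooth functions for the local H\"older--Besov seminorms. The natural Markov variable turns out to be $e^{W_\eps}u_\eps$.

\begin{theorem}\label{THM:GWP}
There are deterministic constants $c_\eps$, depending only on $\eps$, $\lambda$ and $\varrho$, such that the following holds for $\M=\T_\ell$ and for $\M=\R^3$.
\begin{enumerate}
\item[(i)] For each $\eps$, almost surely, \eqref{Reg} has a unique global solution for every continuous initial datum.
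\item[(ii)] Suppose that $e^{W_\eps}u_\eps(0)\to y$ in probability in $E$. Then $(u_\eps,e^{W_\eps}u_\eps)$ converges in probability in $C((0,\infty);E^2)$ to a pair $(u,\bu)$. This limit depends on the initial data only through $y$, it is almost surely continuous in $y\in E$, and $\bu(t)\to y$ as distributions when $t\to0$.
\item[(iii)] For $\chi\in C_c^\infty(\M)$, $1\le p<\infty$ and $t>0$,
\[
\E\sup_{y\in E}\big(\|\chi u(t)\|_{\Cc^{-\eta}}+\|\chi\bu(t)\|_{\Cc^{-\eta}}\big)^p\le C_{\chi,p}(1+t^{-p/2}).
\]
\end{enumerate}
Moreover, for almost every $\xi$, the process $\bu$ is a Feller Markov process on $E$.
\end{theorem}

Part (ii) applies in particular to any fixed continuous datum, however fast it grows. We write $\PP_t$ for the transition kernel of $\bu$ given $\xi$.

\begin{theorem}\label{THM:torus}
Let $\M=\T_\ell$. For almost every $\xi$, the kernel $\PP_t$ has a unique invariant probability measure $\rho_\ell$. This measure is reversible, and there are $c,C>0$, depending on $\xi$ and $\ell$, such that
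\[
\sup_{y\in E}\|\PP_t(y,\cdot)-\rho_\ell\|_{\rm TV}\le Ce^{-ct}.
\]
\end{theorem}

The proof obtains $\rho_\ell$ from truncated Gibbs measures, by removing first an ultraviolet cutoff, along a subsequence, and then a large field cutoff. This is the meaning we give to \eqref{Gibbs}.

\begin{theorem}\label{THM:space}
Let $\M=\R^3$. For integers $\ell\ge20$, let $\rho_\ell$ be the measure associated with the periodization of $\xi|_{[-\ell/2,\ell/2)^3}$. For almost every $\xi$, the sequence $(\rho_\ell)$ is tight in $E$, and each limit point is invariant and reversible for the dynamics on $\R^3$.
\end{theorem}

The proof starts from a change of unknown $u=\psi w$, in the spirit of \cite{HL1,MO}. It replaces the potential by a divergence form operator with H\"older coefficient $\psi^2$. We choose $\psi$ so that it also absorbs the fluctuations of the Wick counterterm. These fluctuations depend on $\psi$ itself, and we identify them by a second order expansion of the heat kernel in the coefficient.

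The equation for $w$ is a $\Phi^4_3$ equation with rough coefficients. We solve it with the decomposition of \cite{DPD} and a dyadic version of the controlled expansions of \cite{GIP,Hai}. For the a priori bound we borrow from Chevyrev and Gubinelli \cite{CG} the idea that the noise is a small perturbation at the length scale set by a large solution. We localize it by using periodic solutions as barriers. The same barriers show that the influence of distant regions is exponentially small, which gives the infinite volume limit.

\begin{remark}
Equation \eqref{SQE} is subcritical. One therefore expects short time existence on a torus to be accessible to the general theory of \cite{Hai,BCCH}, and \cite{CG} gives a priori bounds for coercive subcritical equations once a model is given. The proofs below do not rely on these results.
\end{remark}

\begin{remark}
The cube is the only odd superlinear power which is subcritical in dimension three. We do not treat curved manifolds. On $\R^3$ we do not prove that the whole sequence $(\rho_\ell)$ converges. Uniqueness of the invariant measure is not expected there in general, since the model with $\xi=0$ has a phase transition; see \cite{CGW} and the references therein.
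\end{remark}

\subsection*{Plan of the paper}
Section \ref{SEC:sto} introduces the weighted equation and builds its stochastic objects. Section \ref{SEC:dyn} proves the three theorems, assuming the reduction to the weighted equation, which is carried out in Section \ref{SEC:And}. Appendix \ref{SEC:App} fixes the notation for norms and proves the heat kernel and product estimates.

\section{The stochastic objects}\label{SEC:sto}
We work on a torus $\T=\T_\ell$ and set
\[
\kappa=\min\big(\tfrac1{100},\tfrac12(\eta-\tfrac12)\big),\qquad r_n=2^{-n},\qquad s_n=r_n^2\quad(n\ge0).
\]
Implicit constants may depend on $\ell,\lambda,\eta,\varrho$, but not on $\eps$ or on the functions $a,\beta$ below.

\subsection{The weighted equation}
Let $c_0$ be the small constant of Lemma \ref{LEM:heat}. A weight $a=\psi^2$, $\psi>0$, is \emph{admissible} if $\|a-1\|_{C^{1/3}}\le c_0$. Put $A=1-a^{-1}\dv(a\nabla\cdot)$ and $P_t=e^{-tA}$, and let $p_t(x,y)$ be the symmetric kernel of $P_t$ with respect to $a\,dy$. For a distribution $F$ we set $\Pi_tF(x)=\jb{F,p_t(x,\cdot)}$, so that $P_tf=\Pi_t(af)$.

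Given $\beta\in C(\T)$, let
\[
b=\lambda a^2,\qquad \mathsf f(w)=b(w^3-3\sigma^2w)+a(\beta+\gamma)w,
\]
with $\sigma^2$ and $\gamma$ defined below. We use two regularizations:
\begin{align}
(\dt+A)w+a^{-1}\mathsf f(w)&=\sqrt2\,\psi^{-1}\zeta_\eps,\tag{N}\label{N}\\
(\dt+A)w+\Pi_{\eps^2}\mathsf f(P_{\eps^2}w)&=\sqrt2\,\psi^{-1}\zeta.\tag{G}\label{G}
\end{align}
The first is local, and the second is a gradient system. For \eqref{N} set $\iota=0$ and $h_s(x,\cdot)=\varrho_\eps*(\psi p_s(x,\cdot))$. For \eqref{G} set $\iota=2\eps^2$ and $h_s(x,\cdot)=\psi p_{s+\eps^2}(x,\cdot)$. In both cases define
\begin{gather*}
X(t,x)=\sqrt2\int_{-\infty}^t\int_\T h_{t-s}(x,y)\zeta(ds,dy),\qquad C(s;x,y)=\E[X(t,x)X(t-s,y)],\\
\sigma^2(x)=C(0;x,x),\qquad q_s(x,y)=18\,b(x)b(y)p_{s+\iota}(x,y)C(s;x,y)^2 .
\end{gather*}
A superscript $0$ denotes the same kernel for $a=1$ on $\R^3$, periodized when it is evaluated on $\T$. Finally,
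\[
\gamma_n=\int_{s_{n+1}}^{s_n}\int_{\R^3}q^0_s(x)\,dx\,ds,\qquad \gamma^{(n)}=\sum_{k<n}\gamma_k,\qquad\gamma=\sum_{n\ge0}\gamma_n .
\]
These are constants independent of $a$ and $\ell$. We have $\gamma_n\les1$, and $\gamma<\infty$ for $\eps>0$.

We say that a random family \emph{converges with moments} if it converges in probability as $\eps\to0$ and its norm is bounded in every $L^p(\Omega)$. The next result is proved in Section \ref{SEC:And}.

\begin{proposition}\label{PROP:red}
There are constants $c_\eps$, depending only on $\eps,\lambda,\varrho$, and $\xi$-measurable functions $\psi_\eps\in C^\infty(\T)$, $\beta_\eps\in C(\T)$ with the following properties. The weight $\psi_\eps^2$ is admissible. On any open set, $u$ solves \eqref{Reg} if and only if $u/\psi_\eps$ solves \eqref{N} with coefficients $\psi_\eps,\beta_\eps$. The functions $\beta_\eps$ and $W_\eps$ converge with moments in $C(\T)$, and so do $(\psi_\eps e^{-W_\eps})^{\pm1}$ in $C^{3/4}$.
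\end{proposition}

In the rest of this section $a$ and $\beta$ are deterministic. The kernels $g_r$ are defined in the appendix.

\begin{lemma}
For $s\ge0$,
\begin{equation}\label{cov}
0\le C(s;x,y)\les(\sqrt s+\eps+|x-y|)^{-1},\qquad |C(s;x,y)-C(0;x,y)|\les s^{\frac14}|x-y|^{-\frac32}.
\end{equation}
For $0<s\le1$,
\begin{equation}\label{sunset}
|q_s(x,y)-a(x)q_s^0(x-y)|\les s^{-\frac56}g_{\sqrt{s+\iota}}(x-y).
\end{equation}
\end{lemma}
\begin{proof}
With $r=\sqrt s+\eps$, the bounds \eqref{p1} give
\[
h_s+s|\partial_sh_s|\les e^{-s/2}g_r(x-y),\qquad|\psi(x)h_s(x,y)-h_s^0(x-y)|\les e^{-s/2}r^{\frac13}g_r(x-y).
\]
Insert these in $C(s;x,y)=2\int_0^\infty\int h_{u+s}(x,z)h_u(y,z)\,dz\,du$. This gives the first estimate. For the second, the integral is at most a constant times $\int_0^\infty\min(1,s/u)(\sqrt u+|x-y|)^{-3}du$. We also get $|\psi(x)\psi(y)C-C^0|\les r^{-2/3}$. Now write $q_s=18\lambda^2a(y)\,[a(x)p_{s+\iota}]\,[\psi(x)\psi(y)C]^2$. Replace $a(y)$ by $a(x)$ and each bracket by its flat value. Each error is $O(r^{-5/3}g_{\sqrt{s+\iota}})$. Periodization changes $C^0$ by $O(1)$, which is smaller still.
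\end{proof}

\subsection{Renormalized products}
With $X^{\diamond k}$ the Wick powers of $X$, define
\begin{gather*}
\X_1=3bX,\qquad\X_2=3bX^{\diamond2},\qquad\X_3=bX^{\diamond3},\\
\Phi(t)=\int_0^\infty\Pi_s\X_3(t-s)ds,\qquad\Psi=P_\iota\Phi,\qquad Y_n(t)=\int_{s_{n+1}}^{s_n}\Pi_{s+\iota}\X_2(t-s)ds .
\end{gather*}
For a space-time function $f$ put $S_nf(t)=P_{s_n}f(t-s_n)$ and $\Delta_n=S_{n+1}-S_n$. Then $\Delta_n\Psi$ is given by the formula for $Y_n$, with $\X_3$ in place of $\X_2$. We set
\[
B^{22}_n=\X_2Y_n-a\gamma_n,\qquad B_n^{13}=\X_1\Delta_n\Psi,\qquad B_n^{23}=\X_2\Delta_n\Psi-\gamma_naX .
\]
The \emph{enhanced noise} $\X$ is the collection of the following objects. Its norm $\|\X\|$ is the sum of the indicated norms, taken uniformly over $t\in[-1,T_0]$:
\begin{itemize}
\item $\beta$ in $C(\T)$, and $\Phi,\Psi$ in the parabolic H\"older space of exponent $\frac13$;
\item $aX$, $a\beta X$, $\psi X$ and $\X_1$ in $\Cc^{-1/2-\kappa}$, and $\X_2$ in $\Cc^{-1-\kappa}$;
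\item the products $B_n^{jk}$, measured with the norms \eqref{twoscale} by
\[
\sup_nr_n^{1/8}\big(\|B_n^{22}\|_{n,1/4}+\|B_n^{13}\|_{n,1/4}+r_n^{1/2}\|B_n^{23}\|_{n,3/4}\big).
\]
\end{itemize}
We write $\NN=(1+\|\X\|)^3$.

\begin{proposition}\label{PROP:noise}
For $1\le p<\infty$ we have $\E\|\X\|^p\les_{p,T_0}(1+\|\beta\|_\infty)^p$. Suppose that $\eps_j\to0$, and that admissible weights $a_j$ and functions $\beta_j$ converge uniformly to $a$ and $\beta$. Then the enhanced noises converge in probability. The limit depends only on $(a,\beta,\zeta)$, and is the same for \eqref{N} and \eqref{G}.
\end{proposition}
\begin{proof}
Let $\phi=e^{u^2\Delta}\delta_{x_0}$ with $u\le1$. All objects belong to a fixed finite Wiener chaos, and $\|F_u\|_\infty\les u^{-3/p}\|F_{u/2}\|_{L^p}$. By hypercontractivity \cite{Nua}, a variance bound for $\jb{F,\phi}$ therefore gives bounds on all moments, uniformly in $(x_0,u)$, at the cost of an arbitrarily small power of $u$. We shall use that
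\begin{equation}\label{riesz}
\iint\frac{|f(x)||f(x')|}{|x-x'|^i}\les u^{-i}\|f\|_{(u)}^2\quad(0\le i<3),\qquad\|f\|_{(u)}:=\|f\|_{L^1}+u^3\|f\|_\infty .
\end{equation}

\emph{Step 1: Wick powers.} Let $k\le2$ and let $f$ be bounded. By \eqref{cov}, the variance of $\jb{fX^{\diamond k}(t),\phi}$ is $\les\|f\|_\infty^2u^{-k}$. The variance of its increment over a time $s$ gains a factor $\min(1,s^{1/4}u^{-1/2})$. Hence $fX^{\diamond k}$ is H\"older continuous in time with values in $\Cc^{-k/2-\kappa/2}$, with all moments.

\emph{Step 2: the integrated cube.} Suppose that $\|k(s,\cdot)\|_{(r_n)}\le\omega$ for $s\in[s_{n+1},s_n]$. The cube of the covariance is $\les|s-s'|^{-1/2}|y-y'|^{-2}$, so
\[
\Big\|\int_{s_{n+1}}^{s_n}\jb{\X_3(t-s),k(s,\cdot)}ds\Big\|_{L^2(\Omega)}\les\omega\,r_n^{1/2}.
\]
The range $s\ge1$ is harmless by exponential decay. For $\Psi(t,x)$ we take $\omega\sim1$, and for a spatial increment $\omega\sim(|x-x'|/r_n)^{2/5}$. For a time increment we write
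\[
\Psi(t)-\Psi(t-\tau)=\int_0^\tau\Pi_{s+\iota}\X_3(t-s)ds+\int_0^\infty(\Pi_{s+\tau+\iota}-\Pi_{s+\iota})\X_3(t-\tau-s)ds
\]
and take $\omega\sim(\sqrt\tau/r_n)^{2/5}$. Summing over $n$, Kolmogorov's theorem bounds $\Psi$ in every parabolic H\"older space of exponent below $\frac25$. The same applies to $\Phi$.

\emph{Step 3: the products.} Expand $B_n^{jk}$ according to the number $i$ of contractions between $X^{\diamond j}(t,x)$ and $X^{\diamond k}(t-s,y)$. Each contraction is $O(r_n^{-1})$. Symmetrizing a kernel does not increase its norm. So the $i$-th term, tested against $\phi$, has variance at most a constant times
\[
r_n^{-2i}\iint\frac{\phi(x)\phi(x')}{|x-x'|^{j-i}}\bigg[\iint_{[s_{n+1},s_n]^2}\iint\frac{p_{s+\iota}(x,y)p_{s'+\iota}(x',y')}{(|s-s'|^{1/2}+|y-y'|)^{k-i}}dy\,dy'ds\,ds'\bigg]dx\,dx' .
\]
The bracket is $\les r_n^{4-k+i}(r_n/|x-x'|)^e$ for $0\le e\le\min(k-i,2)$; when $k-i=3$, one power is spent on $|s-s'|$ as in Step 2. For $i\le1$ we choose $e=2-j+i$. The standard deviation is then $\les r_n^{2-(j+k)/2}\,r_n/u$.

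Two terms have $i=2$. In $B_n^{22}$, this term and the counterterm add up to $O(r_n^{1/3})$ by \eqref{sunset}. In $B_n^{23}$, with $\phi_s(y)=\int\phi(x)q_s(x,y)dx$, they add up to
\[
\int_{s_{n+1}}^{s_n}\jb{X(t-s)-X(t),\phi_s}ds+\Big\langle X(t),\int_{s_{n+1}}^{s_n}\phi_s\,ds-\gamma_na\phi\Big\rangle .
\]
We have $\|\phi_s\|_{(u)}\les s^{-1}$. The last test function has $\|\cdot\|_{(u)}$-norm $\les(r_n/u)^{1/4}$. Indeed, \eqref{sunset} replaces $\phi_s$ by $q_s^0*(a\phi)$, we have $q_s^0\les(\sqrt s+\eps)^{-2}g_{\sqrt{s+\iota}}$, and translating $a\phi$ by $z$ changes it by $O((|z|/u)^{1/4})$ in this norm. By \eqref{cov} and \eqref{riesz}, both terms have standard deviation $\les r_n^{-1/2}(r_n/u)^{3/4}$.

Thus, at a fixed time, $\|B_n^{22}\|_{n,1/4}+\|B_n^{13}\|_{n,1/4}+r_n^{1/2}\|B_n^{23}\|_{n,3/4}$ is $O(r_n^{-\kappa})$ in every $L^p(\Omega)$. Each $B_n^{jk}$ is also a Young product of the objects of Steps 1 and 2, smoothed at scale $r_n$. Its time increments are therefore $O(|t-t'|^\nu r_n^{-C})$ in $L^p(\Omega)$, with $\nu,C>0$ independent of $p$. Interpolation and Kolmogorov's theorem bound the supremum in time by $O(r_n^{-2\kappa})$. This proves the moment bound, and shows that large $n$ contribute little to $\|\X\|$, uniformly.

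\emph{Step 4: convergence.} The covariance between two terms of the sequence is $\les(\sqrt s+|x-y|)^{-1}$. Off the diagonal it tends to $\int_s^\infty p_u(x,y)du$, whichever regularizations are used. By dominated convergence, the tested Wick powers and $\Phi(t,x)$ are Cauchy in $L^2(\Omega)$. Steps 1 and 2 give tightness in the required norms, hence convergence in probability, and $\Psi$ has the same limit as $\Phi$. Each $B_n^{jk}$ then converges, by continuity of the Young product and of $\Pi_t$ in the weight. Step 3 controls large $n$.
\end{proof}

We refer to the limit as the case $\eps=0$, in which $\iota=0$.

\begin{lemma}\label{LEM:prod}
For $\eps\ge0$ and $t\in[0,T_0]$, the limits
\[
\U_j=\lim_n\X_1(S_n\Psi)^j\quad(j=1,2),\qquad\V=\lim_n\big(\X_2S_n\Psi-a(\beta+\gamma^{(n)})X\big)
\]
exist when tested against $C^{6/5}$ functions, at a rate controlled by $\NN$. Moreover $\|\U_j\|_{-1/2-\kappa}\les\NN$, and for $\phi\in\Bb(x,r)$ with $r\le1$,
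\[
|\jb{\V(t)-\Psi(t,x)\X_2(t),\phi}|\les\NN r^{-3/4}.
\]
\end{lemma}
\begin{proof}
We may take $r=r_k$. The increments of the three sequences are $B_n^{13}$, $B_n^{13}(S_n\Psi+S_{n+1}\Psi)$ and $B_n^{23}$. By Lemma \ref{LEM:S}, for $n\ge k$ their pairings with $\phi$ are $\les\NN r_n^{1/8}r^{-1/4}$ in the first two cases, and $\les\NN r_n^{1/8}r^{-3/4}$ in the third. It remains to bound the terms of index $k$. By \eqref{dual} and \eqref{S1}, the pairing of $\X_1(S_k\Psi)^j$ with $\phi$ is $\les\NN r^{-1/2-\kappa}$, and that of $\X_2(S_k\Psi-\Psi(t,x))$ is $\les\NN r^{-2/3-\kappa}$. The counterterm contributes $\les\NN(k+1)r^{-1/2-\kappa}$.
\end{proof}

\section{Well-posedness and invariance}\label{SEC:dyn}
\subsection{The equation for the remainder}
Write $X-\Psi+v$ for the solution $w$ of \eqref{N}, or for $P_{\eps^2}w$ in the case of \eqref{G}. If $y=aw(0)$, expanding $\mathsf f$ gives
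\begin{equation}\label{rem}
v=v^\lin-P_\iota I,\qquad I(t)=\int_0^t\Pi_{t-s}\F(v,v-\Psi)(s)\,ds,
\end{equation}
where $v^\lin(t)=\Pi_{t+\iota/2}\,y-\Pi_t(aX(0)-a\Psi(0))$ and, with $z=v-\Psi$,
\begin{equation}\label{force}
\F(v,v')=\lim_n\big(\X_2S_nv+a\gamma^{(n)}v'\big)-\V+\X_1v^2-2\U_1v+\U_2+a\beta z+bz^3 .
\end{equation}
For $\eps>0$ all terms are continuous functions and $\F(v,z)=\mathsf f(X+z)-\X_3$. For $\eps=0$ we take \eqref{rem} as the definition of the equation.

Let $\hn f_{\alpha,t}$ be the supremum of $|f|$ on $[t/2,t]\times\T$, plus $t^{\alpha/2}$ times its parabolic $\alpha$-H\"older seminorm on this set. For $\theta\in\{0,\eta\}$ we use the Banach space of pairs with norm
\[
\|(v,v')\|=\sup_{0<t\le T}t^{\frac\theta2}\Big(\hn v_{\frac23,t}+\tfrac1{12}\hn{v'}_{\frac13,t}+\sup_{n:\,s_n\le t/2}\big(\tfrac{\sqrt t}{r_n}\big)^{\frac54}\|R_n(t)\|_{\frac65,r_n}\Big),
\]
where $R_n=\Delta_nv+(S_nv')Y_n$.

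\subsection{Pathwise local well-posedness}
\begin{proposition}\label{PROP:LWP}
There is $\delta_0>0$ with the following property. Let $\eps\ge0$, $L\ge\NN$, $\Lambda(t)=Lt^{-\theta/2}$ and $T\le1\wedge T_0$, and assume that
\[
\delta:=T\Lambda(T)^2+\NN T^{1/5}\le\delta_0 .
\]
Let $v^\lin$ solve $(\dt+A)v^\lin=0$ on $(0,T]$, with $\|v^\lin(t)\|_\infty\le\Lambda(t)$. Then \eqref{rem} has a unique solution with $\|(v,v-\Psi)\|<\infty$. This norm is $\les L$, and
\begin{equation}\label{Ibound}
\|I(t)\|_\infty\les\delta\big(\tfrac tT\big)^{\frac13}\Lambda(t),\qquad\Big\|I(t)-\int_0^t\Pi_{t-s}(bv^3)ds\Big\|_\infty\les\NN T^{\frac15}\Lambda(t).
\end{equation}
Two such solutions with the same enhanced noise satisfy
\begin{equation}\label{Lip}
\sup_tt^{\frac\theta2}\|I(t)-\tilde I(t)\|_\infty\les\delta\sup_tt^{\frac\theta2}\|v^\lin(t)-\tilde v^\lin(t)\|_\infty .
\end{equation}
Finally, consider a sequence as in Proposition \ref{PROP:noise} which satisfies these hypotheses with the same $L$ and $T$. If $\X$ converges and $v^\lin$ converges locally uniformly, then $v$ converges locally uniformly on $(0,T]\times\T$, and $I$ uniformly, to their counterparts for $\eps=0$.
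\end{proposition}
\begin{proof}
Let $\|(v,v')\|\le ML$, where $M$ is fixed below, and put $H(t)=T^{-1}(T/t)^{2/3}\Lambda(t)$. This function is integrable at $0$ because $\theta<\frac23$. Since $T\Lambda(T)^2\le1$, we have
\begin{equation}\label{H}
\Lambda(t)^3\le T\Lambda(T)^2H(t),\qquad t^{-\frac{1+\kappa}2}\Lambda(t)+t^{-\frac14-\frac\kappa2}\Lambda(t)^2\les T^{\frac15}H(t).
\end{equation}

\emph{Step 1: the force.} We claim that for $\phi\in\Bb(x,r)$ and $r\le2$,
\begin{equation}\label{Fbound}
|\jb{\F(t)-bv(t)^3-z(t,x)\X_2(t),\phi}|\les\NN T^{\frac15}H(t)\big(1\vee\tfrac{\sqrt t}r\big)^{\frac34}.
\end{equation}
Suppose first that $r\le\sqrt t$. We may take $r=r_k$ with $s_k\le t/2$. The increment of the sequence in \eqref{force} is
\[
\X_2\Delta_nv+a\gamma_nv'=\X_2R_n-(S_nv')B_n^{22}+a\gamma_n(v'-S_nv').
\]
By \eqref{dual} at scale $r_n$ and Lemma \ref{LEM:S}, for $n\ge k$ its pairing with $\phi$ is at most a constant times
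\[
\NN\Lambda(t)\Big(r_n^{-1-\kappa}(r_n/\sqrt t)^{\frac54}+r_n^{\frac18}r^{-\frac14}+(r_n/\sqrt t)^{\frac13}\Big).
\]
So the limit exists. For the term of index $k$, \eqref{dual} and \eqref{S1} give
\[
|\jb{\X_2(S_kv-v(t,x))+a\gamma^{(k)}v',\phi}|\les\NN\Lambda(t)\big(r^{-1-\kappa}(r/\sqrt t)^{\frac23}+k\big).
\]
The sum of these contributions is $\les\NN\Lambda(t)t^{-(1+\kappa)/2}(\sqrt t/r)^{3/4}$. Lemma \ref{LEM:prod} gives the same bound for $\V-\Psi(t,x)\X_2$. The other terms of $\F-bv^3$ contribute $\les\NN\Lambda(t)^2r^{-1/2-\kappa}$, by \eqref{dual} with exponent $\frac23$. Now \eqref{H} gives \eqref{Fbound}.

If $r>\sqrt t$, we split $\phi$ by a partition of unity at scale $\sqrt t$. At that scale $z(t,x)\X_2$ itself obeys the bound \eqref{Fbound}, by \eqref{H}. This proves the claim.

\emph{Step 2: H\"older bounds.} By \eqref{p2}, $p_u(x,\cdot)$ is a bounded multiple of an element of $\Bb(x,\sqrt u)$. Using $\Pi_u=P_{u/2}\Pi_{u/2}$, we get for $u\le3$
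\[
\|\Pi_u\F(s)\|_\infty+u^{\frac13}[\Pi_u\F(s)]_{C^{2/3}}\les\delta H(s)(1\vee s/u)^{\frac{1+\kappa}2}.
\]
The same holds for $\F-bv^3$, with $\NN T^{1/5}$ in place of $\delta$. Since $\frac13+\frac{1+\kappa}2<1$ and $tH(t)=(t/T)^{1/3}\Lambda(t)$, integration gives \eqref{Ibound} and the spatial H\"older bound. For time increments, use $I(t+\tau)-I(t)=(P_\tau-1)I(t)+\int_t^{t+\tau}\Pi_{t+\tau-s}\F(s)ds$. We obtain $\hn I_{2/3,t}+\hn{P_\iota I}_{2/3,t}\les\delta\Lambda(t)$.

\emph{Step 3: the remainder.} Consider the map $(v,v')\mapsto(v^\lin-P_\iota I,z)$, where $I$ is built from $\F(v,v')$. The remainder of the image is
\[
-\int_{s_{n+1}}^{s_n}\big[\Pi_{s+\iota}\F(t-s)-S_nz(t)\,\Pi_{s+\iota}\X_2(t-s)\big]ds .
\]
Fix $x$ and set $D=\Pi_{s/2+\iota}\big(\F(t-s)-z(t,x)\X_2(t-s)\big)$. The integrand equals
\[
P_{s/2}D-(S_nz(t)-z(t,x))\,\Pi_{s+\iota}\X_2(t-s).
\]
By Step 1 and the H\"older continuity of $z$,
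\[
|D(y)|\les\delta H(t)(\sqrt t/r_n)^{\frac34}+\NN\Lambda(t)r_n^{-1-\kappa}(r_n/\sqrt t)^{\frac13}(1+|x-y|/r_n).
\]
By \eqref{p2}, \eqref{S1} and \eqref{H}, the local norm $|\cdot|_{6/5,r_n}(x)$ of the integrand is $\les\delta H(t)(\sqrt t/r_n)^{3/4}$. The new remainder is therefore $\les\delta\Lambda(t)(r_n/\sqrt t)^{5/4}$.

\emph{Step 4: conclusion.} We have $\hn{v^\lin}_{2/3,t}+\hn\Psi_{1/3,t}\les\Lambda(t)$ and $\hn v_{1/3,t}\le3\hn v_{2/3,t}$. The image thus has norm at most $CL+\frac14ML+C_M\delta L$. For $M=2C$ and $\delta_0$ small, the ball is preserved. All the expressions above are polynomial in $(v,v')$, so the same estimates apply to differences. They give the Lipschitz constant $\frac14+C_M\delta$, and then \eqref{Lip}. Uniqueness outside the ball follows by increasing $L$, decreasing $T$ and restarting. For $\eps>0$ the fixed point is the usual mild solution, by Gronwall's lemma.

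Along a sequence as in the statement, $v$ is precompact in the local parabolic H\"older space of exponent $\frac35$. Along a convergent subsequence each $R_n$ converges. The limits defining $\F$ are reached uniformly along the sequence, by Step 1 and Lemma \ref{LEM:prod}. Hence $\F(t)$ converges weakly. By Step 2 and dominated convergence, the limit solves \eqref{rem}, and uniqueness identifies it. The convergence of $I$ is uniform up to $t=0$ by \eqref{Ibound}.
\end{proof}

\subsection{Interior estimates}
In this subsection $\eps>0$, and we consider \eqref{N} with a smooth weight. The difference of two solutions solves a linear parabolic equation with bounded coefficients, so the comparison principle holds. We apply Proposition \ref{PROP:LWP} with $\theta=0$, from arbitrary initial times.

For $d\le1$, let $\chi_{x,d}:\T\to[0,1]$ be continuous, equal to $1$ on $B(x,d/3)$ and to $0$ outside $B(x,2d/3)$. If $d\ge K\sqrt T$ and $s\le T$, then \eqref{p1} gives
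\begin{equation}\label{tail}
P_s(1-\chi_{x,d})(x)+\sup_{\partial B(x,d)}P_s\chi_{x,d}\les e^{-cK}.
\end{equation}
This provides \emph{barriers}. Suppose that $v$ is the remainder of a solution on $[t,t+T]\times\bar B(x,d)$, and that $|v|\le L$ there, with $L\ge\NN$. Let $\bar v$ be the periodic solution started at time $t$ from
\[
\chi_{x,d}f+2L(1-\chi_{x,d}),\qquad\text{where }v(t)\le f\le L .
\]
If $K$ is large and $\delta$ is small, \eqref{Ibound} and \eqref{tail} show that $\bar v\ge L$ on the lateral boundary. Hence $v\le\bar v$ in the cylinder. Lower barriers are built in the same way.

\begin{proposition}\label{PROP:CDFI}
If $w$ solves \eqref{N} on $[0,T_0]\times\bar B(x_1,3)$, then $v=w-X+\Psi$ satisfies
\[
|v(t,x)|\les t^{-1/2}+\NN^{5/2}\qquad\text{on }(0,T_0]\times B(x_1,2).
\]
\end{proposition}
\begin{proof}
In the situation above, take $T=\tau L^{-2}$, $d=K\sqrt T$ and $f=L$. Then $\bar v\ge L/2$ everywhere, so the second estimate of \eqref{Ibound} gives
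\[
\bar v(t+T,x)\le L\big(1+Ce^{-cK}-c\tau+C\NN T^{1/5}\big).
\]
Fix $\tau$ small and then $K$ large. We obtain $c'>0$ such that, whenever $L\NN^{-5/2}$ is large enough, the bound $|v|\le L$ on the cylinder implies $|v(t+T,x)|\le(1-c')L$.

Let $D(t,x)=\min(\sqrt t,3-|x-x_1|)$. Let $M$ be the maximum of $|v|/(D^{-1}+\NN^{5/2})$, attained at $(t_*,x_*)$, and put $L=|v(t_*,x_*)|/(1-c'/2)$. Then $L\ge M\NN^{5/2}$ and $K\sqrt T\les D(t_*,x_*)/M$. If $M$ is large, it follows that $|v|\le L$ on $[t_*-T,t_*]\times\bar B(x_*,K\sqrt T)$. Then $|v(t_*,x_*)|\le(1-c')L$, a contradiction. Hence $M\les1$.
\end{proof}

The next lemma adapts the exponential weight method of Davies \cite{Dav}.

\begin{lemma}\label{LEM:gauss}
Let $v,\tilde v$ be periodic solutions bounded by $2L$ at time $t$, with $L\ge\NN$. If $d\le1$, and $\delta$ and $\sqrt T/d$ are small enough, then
\[
|v-\tilde v|(t+T,x)\le\tfrac32\sup_{B(x,d/3)}|v-\tilde v|(t,\cdot)+CLe^{-cd^2/T}.
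\]
\end{lemma}
\begin{proof}
Interpolating linearly between the data, it suffices to estimate the derivative $J$ of the flow. It solves a linear parabolic equation. By \eqref{Lip}, from any starting time in $[t,t+T]$ it satisfies $\|J_sf-P_sf\|_\infty\les\delta\|f\|_\infty$. In particular $\|J\|\le\frac32$. It remains to show that $|J_Tf(x)|\les e^{-cd^2/T}\|f\|_\infty$ when $f$ vanishes on $B(x,d/3)$.

Consider a cylinder of duration $T'\le T$, centre $x'$ and radius $d'=K\sqrt{T'}$. Let $m_0$ and $m_1$ be the maxima of $|Jf|$ on its bottom and on its side. For $K$ large, \eqref{tail} shows that the linear solution started from $1-\chi_{x',d'}$ is at least $\frac12$ on the side and at most $\frac14$ on the axis. Comparing with the solution started from $m_0+2m_1(1-\chi_{x',d'})$, we get $|Jf|\le2m_0+\frac12m_1$ on the axis.

Define $\mu$ by $e^{\mu d'}=\frac32$. The last inequality shows that $\|e^{-\mu|\cdot-x|}Jf\|_\infty$ grows by a factor at most $12$ during a time $T'$. Therefore
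\[
|J_Tf(x)|\le12\exp(C\mu^2T-\mu d/3)\|f\|_\infty .
\]
We choose $\mu=d/(6CT)$, which gives $T'\le T$ and $d'\le1$ when $\sqrt T/d$ is small.
\end{proof}

We now pass to $\R^3$. For $k\in\Z^3$, periodize the restrictions of both noises to $k+[-10,10)^3$, and apply Proposition \ref{PROP:red} on this copy of $\T_{20}$. We call it the \emph{chart} $k$, and denote by $\NN_k$ its value of $\NN$. The $\NN_k$ have moments of all orders, uniformly in $k$ and $\eps$. Since $c_\eps$ is a constant independent of the domain, a solution of \eqref{Reg} on $B(k,3)$ also solves the equation of the chart there.

\begin{proposition}\label{PROP:loc}
For each $T_0$ there are $c,C>0$, independent of $\eps$, such that the following holds. Let $u^1,u^2$ solve \eqref{Reg} on $[0,T_0]\times\bar B(0,R)$ with the same initial value. If $\NN_*=\max_{|k|\le R}\NN_k$ satisfies $R\ge C\NN_*^5$, then
\[
|u^1-u^2|(t,x)\le Ce^{-\max(cR,1/t)}\qquad\text{on }(0,T_0]\times B(0,R/2).
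\]
\end{proposition}
\begin{proof}
Let $D=|u^1-u^2|$ and $|x|\le3R/4$, and work in the chart closest to $x$. By Proposition \ref{PROP:CDFI}, both remainders are bounded on $B(x,1)$ after time $t$ by $L=C(t^{-1/2}+\NN_*^{5/2})$. Apply Lemma \ref{LEM:gauss} to the upper barrier of one and the lower barrier of the other, taking for $f$ their values at time $t$. Since $\psi$ is close to $1$, we obtain $c_1\in(0,1)$ such that
\begin{equation}\label{onestep}
D(t+T,x)\le2\sup_{B(x,d)}D(t,\cdot)+CT^{-1/2}e^{-c_1d^2/T}
\end{equation}
whenever $T\le c_1\min(t,\NN_*^{-5})$ and $\sqrt T/c_1\le d\le1$.

We iterate \eqref{onestep} backwards from time $t_0=t$ and a point of $B(0,R/2)$. Let $n=\max(cR,1/t)$; we may assume $n\ge\max(\NN_*^5,8/c_1)$. Set
\[
T_i=\frac{c_1}4\min\Big(t_i,\frac1{i+n}\Big),\qquad t_{i+1}=t_i-T_i,\qquad d_i^2=\min\big((i+n)t_i,1\big).
\]
These choices are allowed in \eqref{onestep}, and $c_1d_i^2/T_i=4(i+n)$.

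Once $(i+n)t_i\le1$, this quantity decreases by a factor $1-c_1/8$ or better at each step. This happens from the start if $n=1/t$. Otherwise it happens after at most $cRe^{4T_0/c_1}$ steps, because $\sum T_i\le T_0$. Hence $\sum d_i\le R/4$ for $c$ small and $C$ large.

Since $T_i^{-1}\les(4/3)^in$, the accumulated errors are $\sum_i2^iT_i^{-1/2}e^{-4(i+n)}\les e^{-n}$. The remaining term is $2^i\sup_{B(0,3R/4)}D(t_i,\cdot)$. At fixed $\eps$, the function $u^1-u^2$ solves a heat equation with bounded potential and zero initial value. By the maximum principle it vanishes to infinite order at $t=0$ on $B(0,3R/4)$. As $t_i$ eventually decays geometrically, the remaining term tends to $0$.
\end{proof}

\subsection{Globalization and the infinite volume limit}
\begin{proof}[Proof of Theorem \ref{THM:GWP}]
\emph{The torus.} Part (i) follows from the maximum principle, after subtracting the stochastic convolution.

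Given a sequence $\eps\to0$, extract a subsequence along which the initial data and the objects of Proposition \ref{PROP:red} converge almost surely. Condition on $\xi$. By Proposition \ref{PROP:noise}, along a further subsequence the enhanced noises converge almost surely, for every $T_0$. It suffices to prove convergence along it, to a limit determined by the limiting objects.

The initial value $aw(0)=(\psi_\eps e^{-W_\eps})\,e^{W_\eps}u_\eps(0)$ converges in $\Cc^{-\eta}$. Proposition \ref{PROP:LWP} with $\theta=\eta$ gives the convergence of $v$ on some interval $(0,T]$. On $[T,T_0]$, Proposition \ref{PROP:CDFI} bounds $v$ uniformly. Finitely many applications of Proposition \ref{PROP:LWP} with $\theta=0$ then give convergence on $(0,T_0]$, to a solution of \eqref{rem} with $\eps=0$. Now
\begin{equation}\label{rebuild}
u_\eps=\psi X+\psi(v-\Psi),\qquad e^{W_\eps}u_\eps=\psi^{-1}e^{W_\eps}\big(aX+a(v-\Psi)\big).
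\end{equation}
This gives the convergence in (ii), and also (iii) for $t\le1$, even in $\Cc^{-1/2-\kappa}$. The initial value is attained, because $I(t)\to0$ and $P_t\phi\to\phi$ in $C^{3/4}$ for smooth $\phi$.

The argument works on a single event for all convergent sequences of data. A diagonal argument then gives continuity in $y$, and the flow property of \eqref{Reg} passes to the limit. Given $\xi$, the variable $\bu(t)$ depends only on $y$ and $\zeta|_{[0,t]}$. The Markov and Feller properties follow, as does (iii) for $t\ge1$.

\emph{The whole space.} By the Borel--Cantelli lemma, for each fixed $\eps\ge0$ we have almost surely $\max_{|k|\le R}\NN_k\le R^{1/10}$ for large $R$. For an integer $R$, let $u^R_\eps$ be the solution on $\T_{4R+40}$, with periodized noises and with the initial datum smoothly cut off outside $B(0,R+1)$. By Proposition \ref{PROP:loc}, $u_\eps^R$ converges locally uniformly as $R\to\infty$, and the limit is the only solution on $\R^3$. This is (i).

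Extract subsequences as above, for all charts and all tori of integer side simultaneously. For large $R$, Proposition \ref{PROP:loc} gives
\[
|u_\eps-u_\eps^R|\le Ce^{-\max(cR,1/t)}\qquad\text{on }(0,T_0]\times B(0,R/2)
\]
for all small $\eps$ in the subsequence, whatever the initial datum. Part (ii) and the Markov and Feller properties thus follow from the periodic case. Part (iii) follows from Proposition \ref{PROP:CDFI} and \eqref{rebuild} in each chart.
\end{proof}

\subsection{Invariance of the Gibbs measures}
\begin{proof}[Proof of Theorem \ref{THM:torus}]
Fix $\xi$, and let $a,\beta,W$ be the limits in Proposition \ref{PROP:red}. Multiplication by $\psi e^{-W}$ is an automorphism of $E$, so we may use $y=aw$ as the state variable. Consider \eqref{G} with these coefficients, and let $\PP_t^\eps$ be its transition kernel.

\emph{Step 1: the truncated Gibbs dynamics.} Let $w^\lin$ solve \eqref{G} without the nonlinearity. Then $w-w^\lin$ solves an equation in $L^2(a\,dx)$ with a locally Lipschitz nonlinearity. It is global by the $L^2$ energy estimate, since $z\mathsf f(z+k)$ is bounded below when $k$ is bounded. Let $\mathsf F$ be the primitive of $\mathsf f$ vanishing at $0$, and let $\mu$ be the Gaussian measure with covariance $A^{-1}$. The kernel $\PP^\eps_t$ is reversible for
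\[
d\rho^\eps\propto\exp\Big(-\int_\T\mathsf F(P_{\eps^2}w)\,dx\Big)d\mu .
\]
Indeed, compose $P_{\eps^2}$ with a finite rank spectral projection of $A$. The process becomes the product of a finite-dimensional gradient diffusion and an Ornstein--Uhlenbeck process, which is reversible. The projection can be removed, because the projected kernels converge uniformly to $p_{\eps^2}$, the energy estimate is uniform and the densities are bounded.

By Duhamel's formula,
\begin{equation}\label{wG}
w(t)=w^\lin(t)-P_{\eps^2}\big(\Phi(t)-P_t\Phi(0)+I(t)\big).
\end{equation}
The regularizations \eqref{N} and \eqref{G} have the same limiting enhanced noise. We may therefore iterate Proposition \ref{PROP:LWP} along the global solution of Theorem \ref{THM:GWP}. If $y_\eps\to y$ in $E$ and $t>0$, it follows that $aw(t)$ converges to that solution in probability in $\Cc^{-1/2-\kappa}$.

\emph{Step 2: Doeblin's condition.} We use a coupling by change of measure, as in \cite{HM,Bai}. Let $\|y\|_{-\eta},\|y'\|_{-\eta}\le R$, and let $w^s$ solve \eqref{G} with datum $y+s(y'-y)$. The process $t\mapsto w^t(t)$, $t\in[0,1]$, starts from $y$ and ends at $w^1(1)$. It solves \eqref{G} with the additional adapted force $h(t)=\partial_sw^s(t)|_{s=t}$.

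The convergence in Step 1 is uniform on the segment $[y,y']$, and the limiting remainders are bounded in terms of $R$ and $\NN$. Iterating \eqref{Lip} and using \eqref{wG}, we see that for small $\eps$ we have $\|h(t)\|_\infty\le C_Rt^{-\eta/2}$ on $(0,1]$ with probability at least $\frac34$. This bound is square integrable. Switch $h$ off when $\int_0^t\|h\|_{L^2}^2$ exceeds the corresponding value. Girsanov's theorem and the Cauchy--Schwarz inequality give, for every Borel set $B$,
\[
\PP_1^\eps(y',B)\le\tfrac14+C_R'\,\PP_1^\eps(y,B)^{1/2}.
\]
Hence $\|\PP^\eps_1(y,\cdot)-\PP^\eps_1(y',\cdot)\|_{\rm TV}\le1-c_R$. By lower semicontinuity the same holds for $\PP_1$.

By Theorem \ref{THM:GWP}(iii), for $R$ large the ball of radius $R$ has $\PP_1(y,\cdot)$-measure at least $\frac12$ for every $y$. So $\PP_2$ is a strict contraction in total variation. This gives the unique invariant measure $\rho_\ell$ and the exponential bound.

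\emph{Step 3: reversibility.} Let $\chi_R(y)=\min(1,(R+1-\|y\|_{-1/2-\kappa})_+)$. The probability measures proportional to $\chi_R\rho^\eps$ are carried by a fixed compact subset of $E$. Let $\nu_R$ be a limit point as $\eps\to0$. The measure $\chi_R(y)\rho^\eps(dy)\PP_t^\eps(y,dy')\chi_R(y')$ is symmetric. By Step 1, so is
\[
\nu_R(dy)\,\PP_t(y,dy')\,\chi_R(y').
\]
The bound (iii) holds in $\Cc^{-1/2-\kappa}$, so $\sup_y\PP_t(1-\chi_R)(y)\to0$ as $R\to\infty$. Thus $\nu_R(dy)\PP_t(y,dy')$ is symmetric up to $o(1)$ in total variation. In particular $\|\nu_R-\nu_R\PP_2\|_{\rm TV}\to0$, and Step 2 gives $\nu_R\to\rho_\ell$ in total variation. Hence $\rho_\ell(dy)\PP_t(y,dy')$ is symmetric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:space}]
Let $\bu^\ell(t;y)$ be the solution on $\T_\ell$ with periodized noises. Fix a chart $k$. For large $\ell$, Proposition \ref{PROP:CDFI} and \eqref{rebuild} bound $\bu^\ell(1;y)$ in $\Cc^{-1/2-\kappa}$ near $\bar B(k,1)$ by a finite random variable which depends neither on $\ell$ nor on $y$. Since $\rho_\ell$ is invariant, the sequence $(\rho_\ell)$ is tight in $E$.

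Suppose that $y_\ell$ is $\ell$-periodic and $y_\ell\to y$ in $E$. By Proposition \ref{PROP:loc}, on a fixed ball $\bu^\ell(t;y_\ell)$ is within $O(e^{-cR})$ of the solution on $\T_{4R+40}$ with the cut off datum, uniformly in large $\ell$. The same holds for $\bu(t;y)$. The solution on $\T_{4R+40}$ is continuous in its datum, so $\bu^\ell(t;y_\ell)\to\bu(t;y)$.

If $\rho_\ell\to\rho$ along a subsequence, Skorokhod's theorem then shows that the symmetric laws of $(\bu^\ell(0),\bu^\ell(t))$ converge to $\rho(dy)\PP_t(y,dy')$. This measure is therefore symmetric.
\end{proof}

\section{Absorbing the Anderson potential}\label{SEC:And}
This section proves Proposition \ref{PROP:red}. We omit the index $\eps$, and expectations are taken with respect to $\xi$.

\subsection{The exponential transform}
We have $-\Delta G=\delta_0+G'$ with $G'\in C_c^\infty$. As in \cite{MO}, we complement $W=-G*\xi_\eps$ with
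\[
\Theta=|\nabla W|^2-c^{(1)},\qquad W'=G*\Theta,\qquad\Theta'=|\nabla W'|^2-c^{(2)},\qquad\Xi=\nabla e^{2W}\cdot\nabla W' .
\]
The constants $c^{(1)},c^{(2)}$ make $\Theta,\Theta'$ centred, and do not depend on $\ell\ge20$. A direct computation gives
\begin{equation}\label{Z}
\begin{aligned}
Z&:=\xi_\eps+c^{(1)}+c^{(2)}-\Delta(W+W')-|\nabla(W+W')|^2\\
&=G'*(\Theta-\xi_\eps)-\Theta'-e^{-2W}\Xi .
\end{aligned}
\end{equation}

\begin{lemma}\label{LEM:xi}
The following converge with moments: $W$ and $e^{\pm W}$ in $C^{1/2-\kappa}$, $\Theta$ in $\Cc^{-1-\kappa}$, $W'$ in $C^{1-\kappa}$, $\Theta'$ in $\Cc^{-\kappa}$, and $\Xi$ in $\Cc^{-3/5}$.
\end{lemma}
\begin{proof}
Near $0$, the function $G*G$ equals $-|x|/8\pi$ plus a smooth function. So the covariance of $W$ is Lipschitz and that of $\nabla W$ is $O(|x-x'|^{-1})$. This is uniform in $\eps$, also between two values of $\eps$. The claims on $W$, $e^{\pm W}$, $\Theta$ and $W'$ follow as in Steps 1 and 4 of Proposition \ref{PROP:noise}, together with Fernique's theorem.

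\emph{The field $\Theta'$.} Write $\E[\Theta'(x)\Theta'(x')]$ as an integral over $y_1,\dots,y_4$, with weight $\les|x-y_1|^{-2}|x-y_2|^{-2}|x'-y_3|^{-2}|x'-y_4|^{-2}$. Put $d_{ij}=|y_i-y_j|$. Up to symmetry, Wick's formula produces the terms
\[
d_{13}^{-2}d_{24}^{-2},\qquad(d_{13}d_{24}d_{23}d_{14})^{-1},\qquad(d_{12}d_{34}d_{23}d_{14})^{-1}.
\]
The second is at most the sum of two terms of the first kind. The third is at most $(d_{12}d_{34})^{-1}(d_{23}^{-2}+d_{14}^{-2})$. Integrating one variable at a time gives at most a power of $\log|x-x'|$. We conclude as before.

\emph{The field $\Xi$.} For any constant $e_0$,
\begin{equation}\label{Xi}
\Xi=\dv\big((e^{2W}-e_0)\nabla W'\big)+(e^{2W}-e_0)(G'*\Theta)+(e^{2W}-e_0)\Theta .
\end{equation}
Take $e_0=e^{2W(x)}$, and test against a smooth bump of scale $r$ supported in $B(x,r)$. By \eqref{dual}, the first two terms are $O(r^{-1/2-2\kappa})$ in every $L^p(\Omega)$. For the third we write
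\[
e^{2W(y)}-e^{2W(x)}=2(W(y)-W(x))\int_0^1e^{2sW(y)+2(1-s)W(x)}ds
\]
and expand an even moment of order $p$. The Cameron--Martin formula removes the exponentials, at the cost of a bounded factor and a uniformly Lipschitz shift of $W$. Normalize the increments by $r^{-1/2}$ and the gradients by $r^{1/2}$. All shifts and covariances are then bounded, except those between gradients at two points $y_i,y_j$, which are $O(r/d_{ij})$. Gradients at the same point are not paired, since $\Theta$ is centred.

The integrand is thus bounded by $r^{-p/2}$ times a finite sum of products $\prod r/d_{ij}$ over disjoint unions of paths and cycles. These products have bounded averages over $B(x,r)^p$, because $|y-y'|^{-1}$ is a Hilbert--Schmidt kernel on the unit ball. So the third term is $O(r^{-1/2})$, and $\Xi$ has bounded moments in $\Cc^{-1/2-3\kappa}$.

It remains to prove convergence against a fixed test function $\phi$. Take $e_0=0$ in \eqref{Xi}. The first two terms converge as Young products. For the third, apply the Cameron--Martin formula to the mixed second moment of $\jb{e^{2W}\Theta,\phi}$ at two values of $\eps$. The integrand is $O(|y-y'|^{-2})$. It converges off the diagonal, since $\E[W(y)\nabla W(y)]=0$. Hence this term is Cauchy in $L^2(\Omega)$.
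\end{proof}

To obtain an admissible weight, we remove the low frequencies. Let
\[
\mu=C(1+\|W+W'\|_{C^{2/5}})^{30},\qquad V=e^{\Delta/\mu}(W+W'),\qquad U=W+W'-V,
\]
with $C$ so large that $\|e^{2U}-1\|_{C^{1/3}}\le c_0/4$. By \eqref{Z},
\begin{equation}\label{Z1}
\begin{aligned}
\ZZ_1&:=e^{2U}\big(\xi_\eps+c^{(1)}+c^{(2)}-\Delta U-|\nabla U|^2\big)\\
&=e^{2U}(Z+\Delta V+|\nabla V|^2)+\nabla e^{2U}\cdot\nabla V .
\end{aligned}
\end{equation}
Here $\Xi$ appears multiplied by $e^{2(U-W)}$. Since $U$ is bounded and $U-W=W'-V$, the functions $e^{\pm(U-W)}$ converge with moments in $C^{3/4}$. All products are thus Young products, and $\ZZ_1$ converges with moments in $\Cc^{-3/5}$.

\subsection{Fluctuations of the Wick counterterm}
\begin{lemma}\label{LEM:wick}
There are constants $c^{(3)}$, depending only on $\eps$ and $\varrho$, and smooth random functions $\ZZ_2$ converging with moments in $\Cc^{-3/5}$, with the following property. Suppose that $\psi=e^Uf$, where $\psi^2$ is admissible and $f$ converges with moments in $C^{6/5}$. Then the variance $\sigma^2$ in \eqref{N} satisfies
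\[
a\sigma^2=c^{(3)}+e^{-2U}\ZZ_2+\Sigma,
\]
where $\Sigma$ converges with moments in $C(\T)$. Neither $c^{(3)}$ nor $\ZZ_2$ depends on $f$.
\end{lemma}
\begin{proof}
\emph{Step 1: scaling.} View $a$ as a periodic function on $\R^3$, with heat kernel $k^a$ as in Lemma \ref{LEM:heat}. The times $s\ge1$ and the nontrivial periodic images contribute to $a\sigma^2$ a bounded and uniformly convergent function. The rest is
\[
2\int_0^1e^{-2s}a(x)\big\|\varrho_\eps*(\psi k^a_s(x,\cdot))\big\|_{L^2(\R^3)}^2ds .
\]
Let $r$ range over the dyadic numbers in $(\eps/2,1]$. Put $I_r=(\frac14,1]$, except that $I_r=(0,1]$ for the smallest $r$. By scaling and the identity $k^{ca}=k^a/c$, the last integral equals $\sum_rr^{-1}\JJ_r(h_{x,r})$, where $h_{x,r}(y)=a(x+ry)/a(x)-1$ and
\[
\JJ_r(h)=2\int_{I_r}e^{-2r^2s}\int_{\R^3}\Big(\varrho_{\eps/r}*\big(\sqrt{1+h}\,k_s^{1+h}(0,\cdot)\big)\Big)^2dy\,ds .
\]
In this formula, either $s\ge\frac14$ or $\eps/r\ge1$. By Lemma \ref{LEM:heat}, $\JJ_r$ is therefore bounded and holomorphic on $\{\|h\|_\infty<10c_0\}$, and Lipschitz for the norm $\|e^{-c|y|}h\|_\infty$, uniformly in $r$ and $\eps$. It is invariant under $y\mapsto-y$. For fixed $r$ it converges as $\eps\to0$, and so do its Taylor coefficients.

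\emph{Step 2: expansion.} Let $B$ be the closed ball of radius $\log^2(2/r)$, and let $\bar r=r\log^2(2/r)$. Replacing $h$ by $h1_B$ and using Cauchy's estimates, we get for continuous $h$ with $\|h\|_\infty\le5c_0$
\[
\JJ_r(h)=\JJ_r(0)+\int_Bh\,d\nu_r+Q_r(h)+O\big(\|h\|_{C(B)}^3+r^2\big).
\]
Here $\nu_r$ is an even signed measure and $Q_r$ is a quadratic form on $C(B)$. Both are deterministic and uniformly bounded.

Write $Dg(y)=g(x+ry)-g(x)$. On $B$ we have $DW=O(\bar r^{1/2-\kappa})$ and
\[
h_{x,r}=e^{-2U(x)}De^{2U}+f(x)^{-2}D(f^2)+O(\bar r^{6/5})=2DW+O(\bar r^{1-2\kappa}).
\]
Since $\nu_r$ is even, $\int D(f^2)\,d\nu_r=O(\bar r^{6/5})$. Setting $\mathsf q_r(x)=Q_r(DW)$, we obtain
\begin{equation}\label{expand}
\JJ_r(h_{x,r})=\JJ_r(0)+e^{-2U(x)}\int De^{2U}d\nu_r+4\mathsf q_r(x)+O(r^{11/10}).
\end{equation}
The error is uniform in $x$, with a constant bounded in every $L^p(\Omega)$. Define
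\begin{gather*}
c^{(3)}=\sum_rr^{-1}\big(\JJ_r(0)+4\E\mathsf q_r\big),\\
\ZZ_2=\sum_rr^{-1}\Big(\int De^{2U}d\nu_r+4e^{2U}(\mathsf q_r-\E\mathsf q_r)\Big).
\end{gather*}
The variable $\mathsf q_r(x)$ depends only on $\xi$ within distance $4$ of $x$. So $c^{(3)}$ depends neither on $x$ nor on $\ell$. Each error term in \eqref{expand} converges uniformly as $\eps\to0$, and the claim on $\Sigma$ follows by summation.

\emph{Step 3: convergence of $\ZZ_2$.} Each term converges, so a summable bound is enough. By evenness, $\int De^{2U}d\nu_r$ is an average of second differences of step at most $\bar r$. Its $\Cc^{-3/5}$ norm is $\les\bar r^{11/10-\kappa}\|e^{2U}\|_{C^{1/2-\kappa}}$.

For the other term, let $\phi=e^{u^2\Delta}\delta_{x_0}$ with $u\le1$. We claim that
\begin{equation}\label{qr}
\|\jb{\mathsf q_r-\E\mathsf q_r,\phi}\|_{L^2(\Omega)}\les\bar r(\bar r/u)^{1/4}.
\end{equation}
By Kolmogorov's theorem, $\|DW\|_{C(B)}=O(\bar r^{1/2})$ in $L^4(\Omega)$. This settles the case $u\le\bar r$. Otherwise split $G$ smoothly at radius $d=\sqrt{\bar ru}$. The gradient of the outer part has $L^2$ norm $\les d^{-1/2}$, so this part contributes $O(\bar rd^{-1/2})$ to $\|DW\|_{C(B)}$. Dropping it changes $\mathsf q_r$ by $O(\bar r^{3/2}d^{-1/2})$ in $L^2(\Omega)$. The remaining field has size $O(\bar r)$ and range of dependence $O(d)$, so its centred average is $O(\bar r(d/u)^{3/2})$. This proves \eqref{qr}.

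The field $\mathsf q_r$ is quadratic in $\xi$. By hypercontractivity, $\|\mathsf q_r-\E\mathsf q_r\|_{-1/3}=O(\bar r^{5/4})$ in every $L^p(\Omega)$. Multiplication by $e^{2U}\in C^{1/2-\kappa}$ preserves this bound. Both bounds are summable against $r^{-1}$.
\end{proof}

\subsection{Choice of the weight}
\begin{proof}[Proof of Proposition \ref{PROP:red}]
Let $\ZZ=\ZZ_1+3\lambda\ZZ_2$ and $\nu=C(1+\|\ZZ\|_{-3/5})^{10}$. Let $A^U$ and $\Pi^U$ be associated with the weight $e^{2U}$. The operator $\Pi_t^U:\Cc^{-3/5}\to C^{6/5}$ has norm $\les t^{-9/10}$. For $C$ large, the equation
\[
f=1-\int_0^\infty e^{-\nu t}\,\Pi_t^U(\ZZ f)\,dt
\]
is therefore solved by contraction in $C^{6/5}$, and $f$ is so close to $1$ that $\psi=e^Uf$ gives an admissible weight. The function $f$ converges with moments in $C^{6/5}$. It satisfies $(\nu+A^U)(f-1)=-e^{-2U}\ZZ f$, so it is smooth for $\eps>0$. By \eqref{Z1} and Lemma \ref{LEM:wick},
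\begin{align*}
\psi^{-1}\Delta\psi&=\Delta U+|\nabla U|^2+e^{-2U}\ZZ+(\nu+1)(1-f^{-1})\\
&=\xi_\eps+c^{(1)}+c^{(2)}+3\lambda(a\sigma^2-c^{(3)}-\Sigma)+(\nu+1)(1-f^{-1}).
\end{align*}
On the other hand, the substitution $u=\psi w$ turns \eqref{Reg} into
\[
(\dt+A)w+\lambda aw^3+(\xi_\eps+m-1-c_\eps-\psi^{-1}\Delta\psi)w=\sqrt2\,\psi^{-1}\zeta_\eps .
\]
This is exactly \eqref{N} if we set
\[
c_\eps=3\lambda c^{(3)}-c^{(1)}-c^{(2)}-\gamma,\qquad\beta=m-1+3\lambda\Sigma-(\nu+1)(1-f^{-1}).
\]
The convergence statements follow from those for $\Sigma$, $\nu$, $f$ and $e^{\pm(U-W)}$.
\end{proof}

\appendix
\section{Analytic tools}\label{SEC:App}
\subsection{Function spaces}
For a distribution $F$ on $\T$, put $F_u=e^{u^2\Delta}F$. The norm of $\Cc^{-\alpha}$ is $\|F\|_{-\alpha}=\sup_{0<u\le1}u^\alpha\|F_u\|_\infty$. For $\alpha<1$ we also use
\begin{equation}\label{twoscale}
\|F\|_{n,\alpha}=\sup_{0<u\le1}\min\big\{(u/r_n)^\alpha,(u/r_n)^{1+\kappa}\big\}\|F_u\|_\infty .
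\end{equation}
For $r\le2$ and $\alpha\in(0,2)\setminus\{1\}$, let $|f|_{\alpha,r}(y)$ be the $C^\alpha$ norm of $f(y+r\,\cdot)$ on the unit ball. Its supremum in $y$ is denoted by $\|f\|_{\alpha,r}$. These quantities are submultiplicative up to a constant. The set of bumps of scale $r$ at $x$ is
\[
\Bb(x,r)=\big\{\phi:\ |\phi|_{6/5,r}(y)\le r^{-3}(1+|x-y|/r)^{-5}\text{ for all }y\big\}.
\]
Differentiating $\jb{e^{2u^2\Delta}F,\phi}$ in $u$ gives
\begin{equation}\label{LP}
|\jb{F,\phi}|\les\|F_r\|_\infty\|\phi\|_{L^1}+\int_0^r\|F_u\|_\infty\,\omega_\phi(u)\frac{du}u,\qquad\omega_\phi(u)=u^2\|\Delta e^{u^2\Delta}\phi\|_{L^1}.
\end{equation}
Taylor's formula gives $\omega_\phi(u)\les(u/r)^{\alpha'}\int|\phi|_{\alpha',r}$ for $u\le r$. Hence
\begin{equation}\label{dual}
|\jb{F,\phi}|\les r^{-\alpha}\|F\|_{-\alpha}\int_\T|\phi|_{\alpha',r}(y)\,dy\qquad(0<\alpha<\alpha'<2,\ \alpha'\ne1).
\end{equation}
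This contains the continuity of the Young product $\Cc^{-\alpha}\times C^{\alpha'}\to\Cc^{-\alpha}$.

\subsection{Heat kernels of weighted Laplacians}
The following lemma is a standard perturbation argument, with exponential weights of Combes--Thomas type.

\begin{lemma}\label{LEM:heat}
There are $c_0\in(0,\frac1{100})$ and $c>0$ with the following property. For complex $a\in L^\infty(\R^3)$ with $\|a-1\|_\infty<10c_0$, there are kernels $k_t^a(x,y)$, holomorphic in $a$, such that, with $r=\sqrt t$,
\begin{gather*}
|k_t^a|+t|\dt k_t^a|\les r^{-3}e^{-c|x-y|/r},\\
|k_t^a-k_t^{a'}|\les r^{-3}e^{-c|x-y|/r}\,\|e^{-c|x-\cdot|/r}(a-a')\|_\infty .
\end{gather*}
For real $a$, the kernel $k_t^a$ is the heat kernel of $a^{-1}\dv(a\nabla\cdot)$ with respect to $a\,dy$.
\end{lemma}
\begin{proof}
By scaling it is enough to consider $t$ near $1$. Let $z$ lie on the contour $\Gamma=\{1+se^{\pm3\pi i/4}:s\ge0\}$. Equip $W^{1,p}$ with the norm $|z|^{1/2}\|f\|_{L^p}+\|\nabla f\|_{L^p}$, and $W^{-1,p}$ with the dual norm. By Mikhlin's theorem, $z-\Delta:W^{1,p}\to W^{-1,p}$ is invertible uniformly in $z$, for $p\in\{\frac54,2,5\}$.

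Replacing this operator by $za-\dv(a\nabla\cdot)$ is a small perturbation. So is conjugating it by $e^\varphi$, with $\|\nabla\varphi\|_\infty$ small. A Neumann series thus defines the inverse $R_z$, consistently in $p$ and holomorphically in $a$. Since $\delta_x\in W^{-1,5/4}$, there is $c'>0$ such that $\|e^{2c'|x-\cdot|}R_z\delta_x\|_{W^{1,5/4}}\les1$. The resolvent identity gives
\[
\|e^{c'|x-\cdot|}(R_z^a-R_z^{a'})\delta_x\|_{W^{1,5/4}}\les\|e^{-c'|x-\cdot|}(a-a')\|_\infty .
\]
As $W^{1,5/4}\subset L^2$, we may define
\[
k_t^a(x,y)=\frac1{2\pi it}\int_\Gamma e^{tz}\Big(\int_{\R^3}(R_z\delta_x)(R_z\delta_y)\,a\Big)dz .
\]
For real $a$ the inner integral is the kernel of the squared resolvent, so this is the heat kernel. The bounds follow from the Cauchy--Schwarz inequality, with $c=c'/2$. For the factor $R_z\delta_y$ one uses $e^{-c|y-\cdot|}\le e^{c|x-y|}e^{-c|x-\cdot|}$.
\end{proof}

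Let $g_r$ be the periodization of $r^{-3}e^{-c|x|/r}$, where $c>0$ may decrease from line to line. For an admissible weight, $p_t$ is the periodization of $e^{-t}k_t^a$. It is nonnegative, and $P_t1=e^{-t}$. Applying Lemma \ref{LEM:heat} to $a/a(x)$ and to $1$, we get, with $r=\sqrt t$,
\begin{equation}\label{p1}
p_t+t|\dt p_t|\les e^{-t/2}g_r(x-y),\qquad|a(x)p_t(x,y)-p_t^0(x-y)|\les e^{-t/2}r^{\frac13}g_r(x-y).
\end{equation}
We also use the interior Schauder estimate \cite[Section 8.11]{GT}: if $a\in C^{1/3}$ is uniformly elliptic and $\dv(a\nabla f)=k$ weakly in the unit ball, then $\|f\|_{C^{4/3}(B_{1/2})}\les\|f\|_\infty+\|k\|_\infty$. At scale $r\le2$ it gives
\begin{equation}\label{p2}
|p_t(x,\cdot)|_{4/3,r}(y)\les g_r(x-y).
\end{equation}
By \eqref{dual} and the identity $\Pi_t=P_{t/2}\Pi_{t/2}$, it follows that $\|\Pi_tF\|_{6/5,r}\les r^{-\alpha}\|F\|_{-\alpha}$ for $\alpha<\frac65$. Interpolating \eqref{p2} with Lemma \ref{LEM:heat} shows that $\Pi_t:\Cc^{-\alpha}\to C^{6/5}$ is norm continuous under uniform convergence of admissible weights, locally uniformly in $t>0$.

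\begin{lemma}\label{LEM:S}
Let $0<\alpha<1$ and $r_n\le r\le1$. Suppose that on $[t-s_n,t]\times\T$ the function $f$ is bounded by $1$ and has parabolic $\alpha$-H\"older seminorm at most $r^{-\alpha}$. Then
\begin{equation}\label{S1}
|S_nf(t)-f(t,x)|_{6/5,r_n}(y)\les(r_n/r)^\alpha(1+|x-y|/r_n).
\end{equation}
If $\alpha=\frac13$ and $\phi\in\Bb(x,r)$, then
\[
|\jb{FS_nf(t),\phi}|\les(r_n/r)^{\frac14}\|F\|_{n,1/4},\qquad|\jb{F,\phi}|\les(r_n/r)^{\frac34}\|F\|_{n,3/4}.
\]
\end{lemma}
\begin{proof}
For \eqref{S1}, write
\[
S_nf(t)-f(t,x)=P_{s_n}\big(f(t-s_n)-f(t,x)\big)+(e^{-s_n}-1)f(t,x)
\]
and use \eqref{p2}. Now let $\alpha=\frac13$. Taking $y=x$ gives
\[
\|S_nf(t)-f(t)\|_\infty+r_n\|\nabla S_nf(t)\|_{1/5,r_n}\les(r_n/r)^{1/3},
\]
and therefore $\|S_nf(t)\|_{1/3,r}\les1$. Put $\varphi=\phi\,S_nf(t)$. Then $\omega_\varphi(u)\les(u/r)^{1/3}$ for $u\le r$, while for $u\le r_n$
\[
\omega_\varphi(u)\les u(u/r_n)^{1/5}\int|\nabla\varphi|_{1/5,r_n}\les(u/r_n)^{6/5}(r_n/r)^{1/3}.
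\]
Inserting these bounds in \eqref{LP} proves the first pairing estimate. The second follows from \eqref{LP} and $\omega_\phi(u)\les(u/r)^{6/5}$.
\end{proof}

\end{document}
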